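# Lattice approximations of generalised KPZ systems: the full subcritical regime and the optimal rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that renormalised finite-difference approximations of generalised KPZ systems converge in every dimension and throughout the subcritical regime, for Gaussian and non-Gaussian noise. We also obtain a rate. For space-time white noise in one dimension, the uniform error is almost surely $O(\varepsilon^\theta)$ for every $\theta<1/2$, and the exponent $1/2$ is optimal.

## 1. Introduction

We study
$$\partial_tu=\Delta u+F_0(u,\nabla u)+\sum_{i=1}^IF_i(u)\,\xi_i\qquad\text{on }\mathbb R_+\times\mathbb T^d. \tag{1}$$
Here $u$ is vector-valued, the $F_i$ are smooth, and $F_0$ is a polynomial of degree at most two in $\nabla u$. The noise has parabolic regularity just below $\alpha-2$, so (1) is subcritical for $\alpha>0$.

### 1.1 Previous results

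In the continuum, (1) is solved by regularity structures [H, BHZ, CH, BCCH]. Chandra and Ferdinand [CF] solve the scalar Gaussian case with Duch's flow equation [Du]. Their range is $\alpha>0$ for $d\ge2$ and $\alpha>1/4$ for $d=1$, where variances diverge below $1/4$.

On the lattice there are analytic frameworks [HM, EH1], but stochastic estimates have been proved one equation at a time. Examples are KPZ and Burgers [GP, CM] and the parabolic Anderson model [EH2].

For (1), the best result I know is that of Bruned and Nadeem [BN]. They treat a scalar equation whose noise satisfies
$$|\operatorname{cum}(\xi^\varepsilon(z_1),\dots,\xi^\varepsilon(z_p))|\le C_p\sum_{\text{cyclic orders}}\ \prod_{l}(|z_l-z_{l+1}|\vee\varepsilon)^{-\beta} \tag{2}$$
with $\beta=3/2$. Their convergence statement has no rate. It is labelled a meta-theorem, and its fixed-point step is anticipated rather than proved.

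The best rate is due to Gerencsér, Hsu and Steele [GHS]. They obtain the exact rate $1/2$, and the limit of the rescaled error, for the classical KPZ equation with mollified noise. They leave discrete approximations to future work.

**What is new.**

1. We prove lattice convergence for systems, for general finite-range stencils, and in the whole range of $\alpha$ above (Theorem 1). This covers (2) for all $\beta\in[1,2)$ if $d\ge2$, and for $\beta\in[1,3/2]$ if $d=1$ (Proposition 4).
2. We prove an almost sure rate for these schemes (Theorems 2 and 3). Its exponent is optimal for space-time white noise.

All results hold up to the blow-up time of the limit. Unlike [GHS], we do not reach the endpoint exponent.

**Method.** We use the renormalisation-group approach of [Ku, Du], including Duch's induction on cumulants. The truncated flow comes from [DGR], and the use of elementary differentials from [CF]. Cycle bounds come from [EH2], and the comparison with a mollified noise from [HM]. As in [GHS], differences are measured in a weaker norm than solutions.

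The main additional tool is a cycle bound in which each argument of a cumulant has its own scale and its own lattice. The flow preserves this bound.

### 1.2 The schemes

Write $z=(t,x)$, $|z|=|t|^{1/2}+|x|$ and $D=d+2$. A *mesh* is a number $\varepsilon\in\{1,\frac12,\frac13,\dots\}\cup\{0\}$. Let $\Lambda_\varepsilon=\varepsilon\mathbb Z^d/\mathbb Z^d$ and $\Lambda_0=\mathbb T^d$, with their uniform probability measures. Functions on $Z_\varepsilon=\mathbb R\times\Lambda_\varepsilon$ are identified with distributions on $Z_0$.

We write $\bar u$ for multilinear interpolation in space, and $C^b_T$ for the parabolic Hölder space on $[0,T]\times\mathbb T^d$.

Fix finite stencils
$$\Delta_\varepsilon f=\varepsilon^{-2}\sum_yp_y\big(f(\cdot+\varepsilon y)-f\big),\qquad \nabla_j^\varepsilon f=\varepsilon^{-1}\sum_yb_{j,y}f(\cdot+\varepsilon y)\quad(1\le j\le J).$$
We assume that $p_y=p_{-y}\ge0$, that the support of $p$ generates $\mathbb Z^d$, and that $\sum p_y\,y\otimes y=2\,\mathrm{Id}$ and $\sum_yb_{j,y}=0$. Put $\Delta_0=\Delta$ and $\nabla^0_j=\sum_yb_{j,y}\,y\cdot\nabla$, and assume $\nabla_j^0=\partial_j$ for $j\le d$. Finally set $\nabla_0^\varepsilon=\mathrm{Id}$ and $|j|=\mathbf 1_{j\ge1}$.

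The renormalised equation with mesh $\varepsilon$ is
$$\partial_tu=\Delta_\varepsilon u+F_0(u,\nabla_1^\varepsilon u,\dots,\nabla^\varepsilon_Ju)+\sum_iF_i(u)\xi_i+\mathcal C[u], \tag{3}$$
where $F_0$ has degree at most two in the gradients. The counterterm $\mathcal C$ is defined in Section 3. It is a finite sum of deterministic constants times expressions $G(u)$, $G(u)\nabla^\varepsilon_ju$ and $G(u)\nabla^\varepsilon_j[H(u)]$. If the gradient stencils are odd and the law of the noise is invariant under $x\mapsto-x$, only the terms $G(u)$ occur.

### 1.3 The noise

Fix $\alpha\in(0,1)$, $\gamma_0\in(0,\frac12)$ and $\gamma_1\in(0,\frac d2)$. Put
$$\gamma=2\gamma_0+\gamma_1,\qquad\theta_*=2\alpha-2+\gamma,$$
and assume $0<\theta_*\le\alpha$.

For a mesh $\varepsilon$ and $\lambda\in(0,1]$, let $\bar\lambda=\lambda\vee\varepsilon$, $s_\lambda=\lambda/\bar\lambda$ and $V_\lambda=\lambda^2\bar\lambda^d$. The *box* $q=(z,\lambda,\bar\lambda)$ has centre $z$, time radius $\lambda^2$ and space radius $\bar\lambda$.

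Let $\|\psi\|_\lambda$ be the $C^r$ norm formed with the derivatives $\lambda^2\partial_t$ and $\bar\lambda\partial_x$. A *bump* for $q$ is a smooth $\psi$ supported in $q$ with $\|\psi\|_\lambda\le V_\lambda^{-1}$. A *test* of $\xi$ at $q$ is a random variable $\lambda\bar\lambda^{1-\alpha}\xi_i(\psi)$ with $\psi$ such a bump. Define
$$w(q,q')=\Big(\frac{\lambda\lambda'}{\lambda^2+\lambda'^2+|t-t'|}\Big)^{\gamma_0}\Big(\frac{(\bar\lambda\bar\lambda')^{1/2}}{\bar\lambda+\bar\lambda'+|x-x'|}\Big)^{\gamma_1},$$
$$W(q_1,\dots,q_p)=\sum_{\text{cyclic orders}}\prod_{l=1}^pw(q_l,q_{l+1}),\qquad W(q)=1.$$

**Hypothesis (N), with mesh $\varepsilon$.** The noise is centred and stationary under translations by $Z_\varepsilon$. For some $r$ and all $p\ge2$, tests $X_l$ at boxes $q_l$ satisfy
$$|\operatorname{cum}(X_1,\dots,X_p)|\le C_pW(q_1,\dots,q_p). \tag{4}$$
If $\varepsilon>0$, the noise is moreover a càdlàg function on $Z_\varepsilon$ with finite moments, and every box $q$ of scale $\varepsilon$ satisfies
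$$\int_{q\cap Z_\varepsilon}|\mathbb E\,\xi_i(0)\xi_{i'}(z)|\,dz\le C\varepsilon^{D+2\alpha-4}. \tag{5}$$

These bounds are needed only on bounded time windows, and the constants may depend on the window. For a family of noises, $r$ and the constants must be uniform.

Two noises $\xi,\xi'$ satisfying (N) with meshes at most $\delta$ are **$\delta$-coupled** if (4) holds whenever each $X_l$ is one of the following:

- a test of $\xi$ or of $\xi'$;
- $(\lambda/\delta)^{\theta_*}$ times a test of $\xi-\xi'$ at a scale $\lambda\ge\delta$.

### 1.4 Results

Fix $0<a<\alpha$ and $u_0\in C^a(\mathbb T^d)$. Let $\varrho_\delta$ be a smooth, compactly supported parabolic mollifier. Section 3 defines *minimal* and *corrected* counterterms, which coincide when $1/\alpha$ is an integer. The $C_T^b$ norm of a solution that blows up before $T$ is taken to be infinite.

**Theorem 1 (convergence).** Let $\xi$ satisfy (N) with mesh $0$, and use minimal counterterms.

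(a) Let $u^{(\delta)}$ solve (3) with mesh $0$, noise $\varrho_\delta*\xi$ and initial value $e^{\delta^2\Delta}u_0$. There are a random time $T^*\in(0,\infty]$ and a function $u$ on $[0,T^*)\times\mathbb T^d$ such that, for all $T>0$ and $b<a$,
$$\|u^{(\delta)}-u\|_{C^b_T}\to0\quad\text{in probability on }\{T<T^*\}.$$
If $T^*<\infty$, then $\|u(t)\|_{C^a}\to\infty$ as $t\uparrow T^*$.

(b) Let $\xi^\varepsilon$ satisfy (N) with mesh $\varepsilon$, and suppose $\xi^\varepsilon(\psi)\to\xi(\psi)$ in probability for every test function $\psi$. Let $u^\varepsilon$ solve (3) with noise $\xi^\varepsilon$, where $\bar u^\varepsilon(0)$ is bounded in $C^a$ and converges uniformly to $u_0$. Then $\bar u^\varepsilon\to u$ in the same sense.

Part (a) only serves to identify the limit. In (b), the hypothesis on $\xi$ follows from that on $\xi^\varepsilon$ by passing to the limit. If the noises converge only in law, the conclusion holds on a Skorokhod coupling.

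**Theorem 2 (rate).** Suppose that $\xi^\varepsilon$ and $\xi$ are $\varepsilon$-coupled and that $u^\varepsilon(0)=u_0|_{\Lambda_\varepsilon}$. Use corrected counterterms on the lattice. Then almost surely, for all $T<T^*$ and $0<\theta<\min(a,\theta_*)$,
$$\|\bar u^\varepsilon-u\|_{C_T^{a-\theta}}=O(\varepsilon^\theta). \tag{6}$$

By Lemma 6 below, every $\xi$ satisfying (N) has local averages $\xi^\varepsilon$ to which Theorem 2 applies.

**Theorem 3 (Brownian schemes).** Let $1-\alpha\le d/2$. Let $\xi$ be centred Gaussian with covariance $\delta(t)Q(dx)$, where
$$|Q|(B(x,\ell))\lesssim\ell^d(\ell+|x|)^{2\alpha-2}.$$
Drive (3), in the Stratonovich sense, by the Brownian motions obtained by averaging $\xi$ over lattice cells. Start it from $u_0|_{\Lambda_\varepsilon}$. Then there are counterterms for which (6) holds for every $\theta<a$.

Space-time white noise in $d=1$ is the case $\alpha=1/2$. So for $u_0\in C^{1/2}$, the uniform error is $O(\varepsilon^\theta)$ for every $\theta<1/2$.

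This exponent is optimal already for $\partial_tu=\Delta u+\xi$ (compare [DG]). The projection of the heat kernel onto functions constant on cells has squared $L^2$ norm at most $\varepsilon^{-1}$. Hence, given all the cell Brownian motions, $u(t,x)$ is Gaussian with variance at least $\int_0^{c\varepsilon^2}(c's^{-1/2}-\varepsilon^{-1})\,ds\gtrsim\varepsilon$.

**Proposition 4.** Let $\xi^\varepsilon$ be centred, stationary, càdlàg lattice noises that converge in law as distributions. Suppose they satisfy (2) with $1\le\beta<2$ and $\beta\le D/2$. Then they satisfy (N) with $\alpha$ arbitrarily close to $2-\beta$.

## 2. Preliminaries

The integer $r$ will be increased finitely many times. Constant dilations of boxes are harmless, by a partition of unity.

**Lemma 5.** Let $S,S_1,S_2$ be lists of boxes.

(a) $W(q,q',S)\lesssim W(q,S)$ and $W(q,S_1)W(q,S_2)\lesssim W(q,S_1,S_2)$.

(b) Moving the centre of $q$ by $(t,x)$ changes $W(q,S)$ by a factor at most $(1+|t|/\lambda^2+|x|/\bar\lambda)^{2\gamma}$.

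(c) Let $S\neq\emptyset$ and $\mu\le\lambda$. The average of $W((y,\mu,\bar\mu),S)$ over $y\in q$ is $\lesssim(\mu/\lambda)^{2\gamma_0}(\bar\mu/\bar\lambda)^{\gamma_1}W(q,S)$.

*Proof.* We have $w(q_1,q)w(q,q_2)\lesssim w(q_1,q_2)$. Indeed, both time denominators on the left are at least $\lambda^2$, and one of them is at least half the denominator on the right. The space factors are treated in the same way. So a visit to $q$ can be deleted from a closed walk, which gives (a). Part (b) is the triangle inequality.

Since $2\gamma_0<1$ and $2\gamma_1<d$, direct integration bounds the average of $w((y,\mu,\bar\mu),q')^2$ by $C(\mu/\lambda)^{2\gamma_0}(\bar\mu/\bar\lambda)^{\gamma_1}w(q,q')^2$. Each cycle has two factors involving $y$, so Cauchy–Schwarz gives (c). ∎

Let $B_\varepsilon$ be the $(r+1)$-fold spatial convolution of $\varepsilon^{-d}\mathbf 1_{[-\varepsilon/2,\varepsilon/2)^d}$, with $r$ as in (N), and let $B_0$ be the Dirac mass. For $\varepsilon\le\delta$ put $\mathcal Q_{\varepsilon,\delta}\zeta=(B_\varepsilon*\varrho_\delta*\zeta)|_{Z_\varepsilon}$.

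**Lemma 6.** Let $\zeta$ have mesh $0$ or $\varepsilon$. If $\zeta_1,\zeta$ are $\delta_1$-coupled and $\delta\le\delta_1$, then so are $\zeta_1,\mathcal Q_{\varepsilon,\delta}\zeta$. In particular, $\zeta$ and $\mathcal Q_{\varepsilon,\delta}\zeta$ are $\delta$-coupled whenever $\zeta$ satisfies (N).

*Proof.* Let $\psi$ be a bump for $q$, with $r+1$ derivatives, and let $\mathcal Q^*$ be the adjoint of $\mathcal Q_{\varepsilon,\delta}$.

Suppose $\lambda\ge\delta$. A derivative of order at most $r$ of the spline $\varepsilon^d\sum_x\psi(t,x)B_\varepsilon(x-\cdot)$ is a convex combination of nearby difference quotients of $\psi$. Therefore $\mathcal Q^*\psi-\psi$ is $O(\delta/\lambda)$ times a bump for a dilate of $q$.

Suppose $\lambda<\delta$. Then $\mathcal Q^*\psi$ is a bounded multiple of a bump for a dilate of $q^+=(z,\delta,\delta)$. Since $\gamma\le2-\alpha$ and $2\gamma_0<1$,
$$\delta^{\alpha-2}W(q^+,S)\le\delta^{\alpha-2+\gamma}\lambda^{-2\gamma_0}\bar\lambda^{-\gamma_1}W(q,S)\le\lambda^{-1}\bar\lambda^{\alpha-1}W(q,S).$$
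These two cases give (4). The pointwise variance is $O(\delta^{2\alpha-4})$, which gives (5). ∎

**Kernels.** We extend the lattice heat kernel smoothly to $\mathbb T^d$. Choose an even $\eta\in C_c^\infty((-\frac{3\pi}2,\frac{3\pi}2)^d)$ whose $2\pi\mathbb Z^d$-translates sum to one. With $\hat p(k)=\sum_yp_y(1-\cos k\cdot y)$, put
$$P_t(x)=\sum_{k\in2\pi\mathbb Z^d}\eta(\varepsilon k)\,e^{-t\varepsilon^{-2}\hat p(\varepsilon k)+ik\cdot x}.$$
This equals the lattice heat kernel on $\Lambda_\varepsilon$. For every $x\in\mathbb T^d$ it satisfies $\partial_tP=\Delta_\varepsilon P$ and $\int_{\Lambda_\varepsilon}P_t(x-y)\,dy=1$. For $\varepsilon=0$, $P$ is the usual heat kernel.

For $t\le2$, $\ell=\sqrt t\vee\varepsilon$ and every $M$,
$$|\partial_t^i\partial_x^k\nabla_j^\varepsilon P_t(x)|\lesssim\ell^{-d-2i-|k|-|j|}(1+|x|/\ell)^{-M}. \tag{7}$$
If $t\ge\varepsilon^2$, the difference from the mesh-$0$ kernel obeys (7) with an extra factor $\varepsilon/\ell$. Indeed, $\hat p(k)\gtrsim|k|^2$ on $\operatorname{supp}\eta$. So the normalised symbols, as functions of $\ell k$, are bounded in Schwartz space, and their differences are $O(\varepsilon/\ell)$ there. Poisson summation gives both claims.

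Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. A dot denotes $\lambda\partial_\lambda$. Set
$$K_\lambda=\mathbf 1_{t>0}\,\chi(t/\lambda^2)P_t,\qquad\Gamma_\lambda=\dot K_\lambda,\qquad\rho_\lambda=-\lambda^{-2}\chi'(t/\lambda^2)P_t,$$
and write $K^j_\lambda=\nabla^\varepsilon_jK_\lambda$ and $\Gamma^j_\lambda=\nabla^\varepsilon_j\Gamma_\lambda$. Then $(\partial_t-\Delta_\varepsilon)\Gamma_\lambda=-\dot\rho_\lambda$.

The kernel $\Gamma^j_\lambda$ is supported in $\lambda^2\le t\le2\lambda^2$. It and all its scaled derivatives are
$$\lesssim\lambda^2\bar\lambda^{-|j|}V_\lambda^{-1}(1+|x|/\bar\lambda)^{-M}. \tag{8}$$
For two meshes at most $\delta\le\lambda$, the difference of the kernels gains a factor $\delta/\lambda$.

## 3. Trees and counterterms

A *tree* $\tau$ is a rooted tree on $\{1,\dots,n\}$, with $n\le n_*=\lceil6/a\rceil$ and root $\circ$. Each vertex has a type $i\in\{0,\dots,I\}$ and each edge a type $j\in\{0,\dots,J\}$. Call a child a *gradient child* if its edge has $j\ge1$. We require that vertices of type $0$ have at most two gradient children, and that the other vertices, the *noise vertices*, have none.

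Let $n_0$ and $n_\xi$ count the two kinds of vertices. Define
$$m=2n_0-\#\{\text{edges with }j\ge1\},\qquad o=n_\xi+m,\qquad|\tau|=\alpha n_\xi+m-2.$$
There are $n-1$ edges, so $o\ge n_0+1$. Also $o\ge n_\xi$. Hence
$$o\ge(n+1)/2,\qquad\text{and}\qquad|\tau|\ge2\alpha-2\ \text{ if }n\ge2. \tag{9}$$
Cutting an edge of type $j$ gives trees with $|\tau|=|\tau_1|+|\tau_2|+2-|j|$.

Suppose the root has type $i$ and carries subtrees $\tau_1,\dots,\tau_l$ on edges of types $j_1,\dots,j_l$. Define a function of $\mathbf z=(z_v)_{v\in\tau}$ by
$$\Upsilon^\tau[\phi]=(D_{j_1}\cdots D_{j_l}F_i)\big((\nabla^\varepsilon_j\phi(z_\circ))_j\big)\big[\Upsilon^{\tau_1}[\phi],\dots,\Upsilon^{\tau_l}[\phi]\big].$$
Here $D_j$ differentiates in the argument $\nabla^\varepsilon_j\phi$. The function $\Upsilon^\tau[\phi]$ has degree at most $m$ in the gradients of $\phi$.

Let $k$ range over $\emptyset$ and the pairs $(v,j)$ with $v\ne\circ$ and $1\le j\le d$. Put $|\emptyset|=0$ and $|(v,j)|=1$. Let $\nabla_\emptyset=\mathrm{Id}$, and let $\nabla_{(v,j)}$ be $\nabla^\varepsilon_j$ acting on $z_v$. Write $\partial_k$ for the continuum version.

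Take constants $c_{\tau,k}$, for $n\ge2$, that are compatible with relabelling and vanish unless $m+|k|\le1$. For a single vertex of type $i$ put $\Xi_0^\tau=\xi_i$, where $\xi_0=1$ on $Z_\varepsilon$. For $n\ge2$ put
$$\Xi_0^\tau(\psi)=\sum_kc_{\tau,k}\int_{Z_\varepsilon}(\nabla_k\psi)(z,\dots,z)\,dz.$$
The counterterm in (3) is
$$\mathcal C[u](z)=\sum_{\tau:\,n\ge2}\frac1{n!}\sum_kc_{\tau,k}(\nabla_k\Upsilon^\tau[u])(z,\dots,z).$$

For an edge $e$ with parent $v$ and child $v'$, write $z_e=z_v-z_{v'}$. Summing over sets $E$ of edges, define
$$\Xi^\tau_\lambda=\sum_E\ \prod_{e\in E}K_\lambda^{j_e}(z_e)\bigotimes_{\text{components }\sigma\text{ of }\tau\setminus E}\Xi_0^\sigma. \tag{10}$$

For continuous noise, (10) also makes sense when $\varepsilon=0$. A component that carries a derivative has $m=0$, so the edges joining it to its children have type $0$. Its own root is not differentiated. The Leibniz rule, with shifts of order $\varepsilon$ on the lattice, therefore gives the following representation.

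**(R)** $\Xi^\tau_\lambda(\psi)$ is a finite sum of integrals with one variable per component. Each integrand is a product of constants $c$, values of the noise, a spatial derivative or difference of $\psi$ in the non-root variables, and one kernel per edge of $E$. Each kernel is $K_\lambda$ or a first spatial derivative or difference of it. By (8), it has total variation $O(\lambda)$.

The distribution $\Xi_\lambda^\tau$ is supported where $t_\circ-2(n-1)\lambda^2\le t_v\le t_\circ$ for all $v$. Differentiating (10) gives the flow equation
$$\dot\Xi^\tau_\lambda=\sum_e\Gamma_\lambda^{j_e}(z_e)\ \Xi_\lambda^{\tau_1(e)}\otimes\Xi_\lambda^{\tau_2(e)}, \tag{11}$$
where $\tau_1(e),\tau_2(e)$ are obtained by cutting $e$.

**Choice of constants.** Let $\pi_\emptyset=1$ and $\pi_{(v,j)}=\frac1{2\pi}\sin(2\pi(x_v-x_\circ)_j)$. Fix $\vartheta\in C_c^\infty(\mathbb R)$ of integral one, and put $\Pi_k(\Theta)=\Theta(\vartheta(t_\circ)\pi_k)$. If $\Theta$ is a translation-invariant distribution on $Z_\varepsilon^n$ with the above support property, then
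$$\Theta(f(z_\circ)\pi_k)=\Pi_k(\Theta)\int_{Z_\varepsilon}f. \tag{12}$$
Set
$$y_{\tau,k}(\lambda)=\Pi_k(\mathbb E\,\Xi^\tau_\lambda-\Xi_0^\tau),\qquad g_{\tau,k}(\lambda)=c_{\tau,k}+y_{\tau,k}(\lambda).$$
The number $y_{\tau,k}(\lambda)$ involves only constants of smaller trees. Call $|\tau|+|k|$ the *degree* of $(\tau,k)$.

- The **minimal** constants are $c_{\tau,k}=-y_{\tau,k}(1)$ in degrees $\le0$, and zero otherwise.
- The **corrected** constants follow the same rule, except that $c_{\tau,k}=y^*_{\tau,k}-y_{\tau,k}(1)$ in degrees in $(0,\theta_*)$.

Here $y^*_{\tau,k}$ is the limit as $\delta\to0$ of $y_{\tau,k}(1)$ for the noise $\varrho_\delta*\xi$ with minimal constants. Section 6 shows that it exists.

A degree below $\alpha$ forces $n_\xi\ge1$, $m+|k|\le1$ and $n<1+4/\alpha$. So both choices are allowed, and neither depends on $n_*$.

In the reflection-symmetric case, induction on $n$ shows that $\mathbb E\,\Xi_\lambda^\tau$ has parity $(-1)^m$. Then $c_{\tau,k}=0$ unless $m=|k|=0$, as claimed in Section 1.2.

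**Generic exponents.** We use an exponent $\theta\in(0,\theta_*)$ in two regimes. In the *small regime* it lies below all positive degrees. In the *large regime* it lies above all degrees that are smaller than $\theta_*$.

Having fixed $\theta$ and the rule for the constants, we lower $\alpha$ slightly. This preserves (N), the couplings, and the inequalities $a<\alpha$ and $\theta<\theta_*$. Degrees $\le0$ become negative, and no other degree crosses $0$ or $\theta$. So we assume from now on that no degree equals $0$ or $\theta$.

## 4. Stochastic estimates

An *atom* at $(\lambda,\mathbf z)$ is a smooth $\psi$ supported in the product of the boxes $(z_v,\lambda,\bar\lambda)$, with $\|\psi\|_\lambda\le V_\lambda^{-1}$. Put
$$\langle\mathbf z\rangle_\lambda=1+\max_{v,v'}\Big(\frac{|t_v-t_{v'}|}{\lambda^2}+\frac{|x_v-x_{v'}|}{\bar\lambda}\Big),\qquad A_\tau(\lambda)=\begin{cases}\bar\lambda^{|\tau|}s_\lambda^{-1},&n=1,\\ \bar\lambda^{|\tau|},&n\ge2.\end{cases}$$
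Let $M_0=Dn_*$. We use two decompositions.

**(D1)** Let $\mu\le\lambda$. A partition of unity writes an atom at $(\lambda,\mathbf z)$ as $CV_\mu/V_\lambda$ times a sum of atoms at $(\mu,\mathbf y)$. Each $y_v$ runs over a grid of scale $\mu$ in a dilate of the box at $z_v$, and $\langle\mathbf y\rangle_\mu\gtrsim\langle\mathbf z\rangle_\lambda$. For fixed $y_\circ$, we have $\sum\langle\mathbf y\rangle_\mu^{-M_0}\lesssim1$.

**(D2)** Let $\psi$ be supported in a product of boxes, with enough scaled derivatives bounded by one. Fourier expansion on the doubled boxes gives $\psi=\sum_lc_l\psi_l$. The $\psi_l$ are tensor products of cut-off Fourier modes of norm at most one, and they do not depend on $\psi$. The $|c_l|$ are bounded by a fixed summable sequence.

Fix a bounded time window. Let $[\Theta]_\lambda$ be the supremum of $\langle\mathbf z\rangle_\lambda^{M_0}|\Theta(\psi)|$ over atoms of scale $\lambda$ with $t_\circ$ in that window. For $\kappa>0$ define
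$$\|\Xi\|=\sup_{\tau,\ \lambda\le1}\frac{\lambda^\kappa[\Xi^\tau_\lambda]_\lambda}{A_\tau(\lambda)},\qquad d_\delta(\Xi,\Xi')=\sup_{\tau,\ \delta\le\lambda\le1}\Big(\frac\lambda\delta\Big)^\theta\lambda^{\kappa-|\tau|}[\Xi^\tau_\lambda-\Xi'^\tau_\lambda]_\lambda.$$

**Proposition 7.** Let $\xi,\xi'$ be $\delta$-coupled, with meshes $\varepsilon,\varepsilon'$. A noise of mesh $0$ is here assumed smooth, with finite moments. Suppose that:

1. in negative degrees, $g_{\tau,k}(1)=g'_{\tau,k}(1)=0$;
2. in degrees above $\theta$, $c_{\tau,k}=c'_{\tau,k}=0$;
3. if there are degrees in $(0,\theta)$, then $\delta=\varepsilon$, and in those degrees $c'_{\tau,k}=0$ and $|g_{\tau,k}(1)-g'_{\tau,k}(1)|\le\delta^\theta$.

Then for every $p<\infty$ and $\kappa>0$, and for $r$ large enough, the variables $\|\Xi\|$, $\|\Xi'\|$ and $d_\delta(\Xi,\Xi')$ are bounded in $L^p$. Moreover
$$|g_{\tau,k}(1)-g'_{\tau,k}(1)|\lesssim\delta^\theta,\qquad|c_{\tau,k}|\lesssim\varepsilon^{|\tau|+|k|}\quad(\varepsilon>0). \tag{13}$$
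The bounds are uniform in $\varepsilon,\varepsilon',\delta$. They depend on the noises only through the constants in (4) and (5).

*Proof.* Let $\psi$ be an atom at $(\lambda,\mathbf z)$. An *entry* at the box $q=(z_\circ,\lambda,\bar\lambda)$ is one of the random variables
$$\frac{\langle\mathbf z\rangle^M_\lambda}{A_\tau(\lambda)}\Xi^\tau_\lambda(\psi),\qquad\text{its primed version},\qquad\Big(\frac\lambda\delta\Big)^\theta\frac{\langle\mathbf z\rangle_\lambda^M}{A_\tau(\lambda)}(\Xi^\tau_\lambda-\Xi'^\tau_\lambda)(\psi)\quad(\lambda\ge\delta).$$
We claim that for all $M$ and $p\ge1$, entries with arbitrary trees and scales satisfy
$$|\operatorname{cum}(Y_1,\dots,Y_p)|\lesssim W(q_1,\dots,q_p). \tag{14}$$

We use induction on the total number of edges in the $p$ trees. Suppose there are no edges. Entries of type $0$ are then deterministic and bounded, by a Riemann sum estimate in the case of a difference. For noise entries, (14) is the hypothesis.

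Now suppose that the tree $\tau$ of $Y_1$ has $n\ge2$ vertices. Write $S=(q_2,\dots,q_p)$.

**Step 1: the derivative.** Define $\dot Y$ like an entry for $\tau$, at $(\mu,\mathbf y)$ with box $q$, but with $\dot\Xi$ in place of $\Xi$. We show that
$$|\operatorname{cum}(\dot Y,Y_2,\dots,Y_p)|\lesssim s_\mu^{\mathbf 1_{n\ge3}}\,W(q,S). \tag{15}$$

Apply (11). For a difference, telescope the three factors in (11), so that each term contains exactly one difference. Note that
$$A_{\tau_1}(\mu)A_{\tau_2}(\mu)\,\mu^2\bar\mu^{-|j|}\le s_\mu^{\mathbf 1_{n\ge3}}A_\tau(\mu).$$
Also, $\langle\mathbf y\rangle_\mu$ is bounded by the product of the corresponding weights of $\tau_1$, $\tau_2$ and the cut edge. So (8) and (D2) give
$$\dot Y=s_\mu^{\mathbf 1_{n\ge3}}\langle\mathbf y\rangle_\mu^{-2\gamma}\sum_lc_l\,U_lU_l',\qquad\sum_l|c_l|\lesssim1. \tag{16}$$
Here $U_l,U'_l$ are entries of scale $\mu$ for the two subtrees, with a larger $M$.

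The product formula for cumulants reads
$$\operatorname{cum}(UU',Y_S)=\operatorname{cum}(U,U',Y_S)+\sum_{S=S_1\sqcup S_2}\operatorname{cum}(U,Y_{S_1})\operatorname{cum}(U',Y_{S_2}).$$
Every cumulant on the right has fewer edges, so (14) applies to it. By Lemma 5(b), the box of $U'$ can be moved to $q$ at a cost $\langle\mathbf y\rangle_\mu^{2\gamma}$. Lemma 5(a) then gives (15).

**Step 2: $p\ge2$.** Write $\Xi_\lambda^\tau=\Xi^\tau_0+\int_0^\lambda\dot\Xi^\tau_\mu\frac{d\mu}\mu$. The first term is deterministic and does not contribute. By (D1), (15) and Lemma 5(c), the cumulant is at most $CW(q_1,S)$ times
$$\int_0^\lambda\Big(\frac{\bar\mu}{\bar\lambda}\Big)^{|\tau|+\gamma}\Big(\frac{s_\mu}{s_\lambda}\Big)^{2\gamma_0}\frac{d\mu}\mu.$$
Both ratios are at most one, and their product is $\mu/\lambda$. By (9), $|\tau|+\gamma\ge\theta_*$. So the integral is bounded.

For a difference, treat the two noises separately when $\mu\le\delta$. This gives $(\delta/\lambda)^{|\tau|+\gamma}$. The range $\mu>\delta$ gives $\int_\delta^\lambda(\delta/\mu)^\theta(\mu/\lambda)^{|\tau|+\gamma}\frac{d\mu}\mu$. Both are $O((\delta/\lambda)^\theta)$, because $\theta<\theta_*$.

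**Step 3: $p=1$, scales below the mesh.** For an atom at $(\lambda,\mathbf z)$ with $\lambda\le\varepsilon$, we claim
$$|(\mathbb E\,\Xi_\lambda^\tau-\Xi_0^\tau)(\psi)|\lesssim\varepsilon^{|\tau|}\langle\mathbf z\rangle_\lambda^{-M}. \tag{17}$$
For $n\ge3$, integrate (15) using (D1) and the factor $s_\mu$.

For $n=2$, the distribution is $K^j_\lambda(z_e)\,\mathbb E[\xi_i(z_1)\xi_{i'}(z_2)]$. With two noise vertices we have $j=0$, and (5) and (7) give $\varepsilon^{2\alpha-2}$. With one noise vertex it vanishes. With none, (7) gives $\lambda^2\varepsilon^{-|j|}\le\varepsilon^{|\tau|}$. This proves (17).

**Step 4: $p=1$, the local coefficients.** Let $e_\mu=\mathbb E\,\dot\Xi_\mu^\tau$ for $\mu>\varepsilon$, and let $\nu(d\mu)=\mathbf 1_{\mu>\varepsilon}\,d\mu/\mu$. If $\varepsilon>0$, add to $\nu$ a unit mass at $\varepsilon$, and put $e_\varepsilon=\mathbb E\,\Xi^\tau_\varepsilon-\Xi^\tau_0$. Then, for $\lambda\ge\varepsilon$,
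$$\mathbb E\,\Xi^\tau_\lambda=\Xi^\tau_0+\int_{[0,\lambda]}e_\mu\,\nu(d\mu).$$

By (15) and (17), $e_\mu$ is $O(\mu^{|\tau|}\langle\mathbf y\rangle_\mu^{-M})$ on atoms at $(\mu,\mathbf y)$. Summing over boxes gives $|\Pi_k(e_\mu)|\lesssim\mu^{|\tau|+|k|}$. For $\mu>\delta$, both bounds hold for $e_\mu-e'_\mu$ with an extra factor $(\delta/\mu)^\theta$. We deduce
$$|g_{\tau,k}(\lambda)|\lesssim\lambda^{|\tau|+|k|}\quad(\lambda\ge\varepsilon),\qquad|g_{\tau,k}(\lambda)-g'_{\tau,k}(\lambda)|\lesssim(\delta/\lambda)^\theta\lambda^{|\tau|+|k|}\quad(\lambda\ge\delta), \tag{18}$$
together with the primed version of the first bound:

- In negative degrees, integrate down from $1$.
- In degrees above $\theta$, integrate up from $0$, treating the two noises separately below $\delta$.
- In degrees in $(0,\theta)$, integrate $g-g'$ down from $1$ and $g'$ up from $0$. The bound on $g$ follows because $\delta=\varepsilon$.

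Taking $\lambda=1$ and $\lambda=\varepsilon$ in (18) proves (13) for $\tau$. Together with (17), this proves (14) for $p=1$ and $\lambda\le\varepsilon$.

**Step 5: $p=1$, scales above the mesh.** For an atom $\psi$ at $(\lambda,\mathbf z)$ with $\lambda\ge\varepsilon$, let
$$\mathcal T\psi=\sum_k\pi_k\,(\partial_k\psi)(z_\circ,\dots,z_\circ).$$
Write $\int_{\rm diag}$ for the integral over the diagonal of $Z_\varepsilon^n$. By (12),
$$\mathbb E\,\Xi_\lambda^\tau(\psi)=\sum_kg_{\tau,k}(\lambda)\int_{\rm diag}\partial_k\psi+\sum_{|k|=1}c_{\tau,k}\int_{\rm diag}(\nabla_k-\partial_k)\psi+\int_{[0,\lambda]}e_\mu(\psi-\mathcal T\psi)\,\nu(d\mu).$$

The first two terms, and $\mathcal T\psi$ itself, vanish unless $\langle\mathbf z\rangle_\lambda\lesssim1$. The first term is $O(\lambda^{|\tau|})$ by (18). The second vanishes if $\varepsilon=0$, and otherwise is $O(\varepsilon^{|\tau|+2}\lambda^{-2})$ by (13).

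On the product of the $\mu$-boxes at $\mathbf y$, Taylor's formula gives
$$\|\psi-\mathcal T\psi\|_\mu\lesssim V_\lambda^{-1}(\mu/\lambda)^2\langle\mathbf y\rangle_\mu^2.$$
Summing over these boxes bounds the third term by $C\langle\mathbf z\rangle_\lambda^{-M}\lambda^{-2}\int_{[0,\lambda]}\mu^{|\tau|+2}\nu(d\mu)$. Since $|\tau|+2\ge2\alpha>\theta$, this is $O(\lambda^{|\tau|}\langle\mathbf z\rangle_\lambda^{-M})$.

For a difference, each term gains a factor $(\delta/\lambda)^\theta$. In the first term, use (18) and the relative Riemann sum error $O(\delta/\lambda)$. The second term already has this gain. In the third, split the integral at $\delta$ as in Step 2. This completes the proof of (14).

**Step 6: suprema.** Since $W\lesssim1$, (14) bounds all moments of entries. By (16) and Hölder's inequality, the moments of $\dot Y$ are bounded too.

By (D2), the supremum over atoms with given centres has bounded moments. By (D1) with $\mu=\lambda$, it suffices to take centres on a grid. There are $O(\lambda^{-D})$ positions for the root, and the other positions are summable for large $M$. Hence
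$$\big\|[\Xi^\tau_\lambda]_\lambda\big\|_{L^p}+\big\|[\dot\Xi^\tau_\lambda]_\lambda\big\|_{L^p}\lesssim\lambda^{-D/p}A_\tau(\lambda).$$
For $\lambda\in[\mu,2\mu]$ we have $[\Xi^\tau_\lambda]_\lambda\lesssim[\Xi^\tau_\mu]_\mu+\int_\mu^{2\mu\wedge1}[\dot\Xi^\tau_{\mu'}]_{\mu'}\frac{d\mu'}{\mu'}$. Take $p>D/\kappa$ and sum over dyadic $\mu$. Differences are treated in the same way, with $\mu=2^l\delta$. ∎

## 5. Deterministic stability

In this section $0<\theta<a$ and $b=a-\theta$. Take $\kappa$ so small that
$$a_1:=\min(\alpha,2a)-\kappa>a,\qquad\sigma:=1-2\kappa>a.$$

A *datum* consists of a mesh, a path of the noise, constants $c_{\tau,k}$ and an initial value. For mesh $0$, the noise and the initial value are smooth.

Equation (3) then has a unique classical solution, which continues as long as its $C^a$ norm stays bounded. On a lattice it is an ODE. For mesh $0$, this follows from the usual contraction argument in the norm $\sup_t(\|u(t)\|_{C^a}+t^{(1-a)/2}\|\nabla u(t)\|_\infty)$. So we only need a priori estimates.

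**Lemma 8.** Let $h\in(0,1)$ and $L\ge2$. Let $v$ be continuous on $[0,T]\times\Lambda_\varepsilon$, with $T\le1$. Suppose $\|(v-\rho_\lambda*v)(t)\|_\infty\le Q\lambda^h$ whenever $L\lambda^2\le t\le T$. Then $v(t)-P_tv(0)$ has parabolic $C^h$ norm at most $C(L,h)Q$.

*Proof.* Fix $s$ and put $f(l)=\sup_{s\le t\le s+l}\|v(t)-P_{t-s}v(s)\|_\infty$. The value $(\rho_\lambda*v)(t)$ is an average of $P_{t'}v(t-t')$ over $t'\in[\lambda^2,2\lambda^2]$. Taking $\lambda^2=(t-s)/L$ gives $f(l)\le Ql^{h/2}+f((1-1/L)l)$. Since $f(0+)=0$,
$$\|v(t)-P_{t-s}v(s)\|_\infty\lesssim Q(t-s)^{h/2}. \tag{19}$$

With $l_k=2^{-k}t$,
$$v(t)-P_tv(0)=\sum_{k\ge1}P_{l_k}\big[v(t-l_k)-P_{l_k}v(t-2l_k)\big].$$
The $k$-th term has size $O(Ql_k^{h/2})$ and Lipschitz constant $O(Ql_k^{(h-1)/2})$. This gives the Hölder bound in space. The bound in time follows from (19) and $\|P_lf-f\|_\infty\lesssim l^{h/2}\|f\|_{C^h}$. ∎

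The next lemma handles the initial layer $t\lesssim\lambda^2$.

**Lemma 9.** Let $h,\sigma'\in(0,1]$, $L\ge1$ and $\delta\ge0$. Let $\lambda_0$ be small, depending on $h$ and $C_1$. Suppose $0\le e(\lambda,t)\le Q\lambda^{-3}$ for $\delta<\lambda\le\lambda_0$ and $t\ge0$. Suppose that on $\{t\ge2L\lambda^2\}$ the function $\lambda^{-\sigma'}e$ is bounded and
$$e(\lambda,t)\le Q\lambda^{\sigma'}+C_1\lambda^h\sup_{\delta<\mu\le\lambda}e(\mu,t-L\lambda^2).$$
Then $e(\lambda,t)\le2Q\lambda^{\sigma'}$ for $t\ge10L\lambda^2/h$.

*Proof.* Let $\omega(\lambda,t)=\max(\lambda^{\sigma'},\lambda^{ht/(2L\lambda^2)-4})$. It has three properties:

- $\omega(\lambda,t)\ge\lambda^{-3}$ for $t\le2L\lambda^2$.
- $\omega(\lambda,t-L\lambda^2)\le\lambda^{-h/2}\omega(\lambda,t)$.
- For $t\ge L\lambda^2$, $\omega(\cdot,t)$ is nondecreasing on $(0,\lambda]$, provided $h|\log\lambda_0|\ge4$.

So $N=\sup e/\omega$ is finite and satisfies $N\le Q+C_1\lambda_0^{h/2}N$. Thus $N\le2Q$. Finally, $\omega=\lambda^{\sigma'}$ for $t\ge10L\lambda^2/h$. ∎

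**Proposition 10.** For every $K$ there are $T_0>0$ and $C$, independent of the meshes and of $\delta$, with the following properties.

(a) If $\|\Xi\|\le K$ and $\|\bar u(0)\|_{C^a}\le K$, then $u$ exists on $[0,T_0]$. There it satisfies $\|\bar u\|_{C^a_{T_0}}\le C$ and $\|\bar u(t)\|_{C^{a_1}}\le Ct^{-1/2}$.

(b) For two such data with meshes at most $\delta$ and $d_\delta(\Xi,\Xi')\le K$,
$$\|\bar u-\bar u'\|_{C^b_{T_0}}\le C\big(\delta^\theta+\|\bar u(0)-\bar u'(0)\|_{C^b}\big).$$

*Proof of (a).* The heat flow of $u(0)$ has $C^a_T$ norm at most $C_2K$. Assume that $u$ exists on $[0,T]$ with $\|\bar u\|_{C^a_T}\le C_2K+2$. Constants below may depend on $K$.

Extend $u$ to be constant in time outside $[0,T]$. Put
$$S=(\partial_t-\Delta_\varepsilon)u,\qquad\phi_\lambda=\rho_\lambda*u,\qquad\text{so that}\quad\dot\phi_\lambda=-\Gamma_\lambda*S.$$
By (7) and $\int_{\Lambda_\varepsilon}P_t(x-y)\,dy=1$,
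$$\|\phi_\lambda\|_\lambda\lesssim1,\qquad\|\nabla^\varepsilon_j\phi_\lambda\|_\lambda\lesssim\bar\lambda^{a-1}\quad(j\ge1). \tag{20}$$

Define the effective force and the remainder by
$$\mathcal F^\tau_\lambda[\phi](\psi)=\frac1{n!}\,\Xi^\tau_\lambda\big(\psi(z_\circ)\Upsilon^\tau[\phi]\big),\qquad\mathcal F_\lambda=\sum_\tau\mathcal F_\lambda^\tau,\qquad R_\lambda=S-\mathcal F_\lambda[\phi_\lambda].$$
Equation (3) says that $S=\mathcal F_0[u]$ on $(0,T)$. By (R), it follows that $|R_\lambda|\le C_u\lambda$ there, for some finite $C_u$ depending on the datum.

Differentiating $\Upsilon^{\tau_1}$ in the direction $\Gamma_\lambda*\mathcal F_\lambda^{\tau_2}$ attaches $\tau_2$ to each vertex of $\tau_1$ by each type of edge. These are exactly the terms of (11). The factorials match because the labels can be divided in $\binom{n_1+n_2}{n_1}$ ways. Evaluating all forces at $\phi_\lambda$, we obtain
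$$\dot R_\lambda=D\mathcal F_\lambda(\Gamma_\lambda*R_\lambda)+H_\lambda,\qquad H_\lambda=\sum_{n_1+n_2>n_*}D\mathcal F_\lambda^{\tau_1}(\Gamma_\lambda*\mathcal F_\lambda^{\tau_2}). \tag{21}$$

For a distribution $f$, let $|f|_{\lambda,t}$ be the supremum of $|f(\psi)|$ over bumps of scale $\lambda$ that are centred at a time $\ge t$ and vanish after time $T$. By (D1), $|f|_{\lambda,t}\lesssim|f|_{\mu,t-2\lambda^2}$ for $\mu\le\lambda$. By (8),
$$\|\Gamma_\lambda^j*f\|_\lambda\lesssim\lambda^2\bar\lambda^{-|j|}|f|_{\lambda,t}\quad\text{on the times }[t+3\lambda^2,\,T+\lambda^2]. \tag{22}$$

By (20), $\|\Upsilon^\tau[\phi_\lambda]\|_\lambda\lesssim\bar\lambda^{m(a-1)}$. Let $L_0=2n_*+3$. Summing over atoms and using the time support of $\Xi^\tau_\lambda$, we get
$$\begin{aligned}|\mathcal F_\lambda^\tau|_{\lambda,0}&\lesssim\lambda^{-2-\kappa}\,\bar\lambda^{\alpha n_\xi+am}s_\lambda^{n\wedge2},\\ |D\mathcal F^\tau_\lambda(\Gamma_\lambda*f)|_{\lambda,t}&\lesssim\lambda^{-\kappa}\,\bar\lambda^{a\max(o-1,1)}s_\lambda^{n\wedge2}\,|f|_{\lambda,t-L_0\lambda^2}.\end{aligned}$$
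For the second line, differentiating in a gradient replaces a factor $\bar\lambda^{a-1}$ by $\lambda^2\bar\lambda^{-1}$. This can happen only if $m\ge1$, and then $o\ge2$.

In $H_\lambda$, (9) gives $a(o_1+o_2-1)\ge3$, and $s_\lambda$ appears to a power at least $3$. Therefore
$$|\mathcal F_\lambda|_{\lambda,0}\lesssim\lambda^{a_1-2},\qquad|H_\lambda|_{\lambda,L_0\lambda^2}\lesssim\lambda^\sigma,\qquad|D\mathcal F_\lambda(\Gamma_\lambda*f)|_{\lambda,t}\lesssim\lambda^{a-\kappa}|f|_{\lambda,t-L_0\lambda^2}. \tag{23}$$

Let $e(\lambda,t)=|R_\lambda|_{\lambda,t}$. Since $u$ is bounded, $e\lesssim\lambda^{-2}$. Integrating (21) from $0$ to $\lambda$ and using (23) gives the recursion of Lemma 9, with $L=L_0+2$, $h=a-\kappa$ and $\sigma'=\sigma$. The boundedness hypothesis of that lemma follows from $|R_\lambda|\le C_u\lambda$. Hence, for some $L_1$,
$$|R_\lambda|_{\lambda,L_1\lambda^2}\lesssim\lambda^\sigma\qquad(\lambda\le\lambda_0). \tag{24}$$

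By (22)–(24), $|\Gamma_\lambda*S|\lesssim\lambda^{a_1}$ at times in $[(L_1+3)\lambda^2,T]$. Integrating in $\lambda$ gives $|u-\phi_\lambda|\lesssim\lambda^{a_1}$ at those times.

Let $T\le\lambda_0^2$. Lemma 8 with $h=a$ gives $\|\bar u\|_{C^a_T}\le C_2K+CT^{(a_1-a)/2}$. For $T\le T_0$ small, this is at most $C_2K+1$. A continuity argument in $T$ proves existence and the first bound. Lemma 8 with $h=a_1$ proves the second.

*Proof of (b).* Let $T\le T_0$, $v=\bar u-\bar u'$ and $E=\delta^\theta+\|v\|_{C^b_T}$. Let $\rho^0_\lambda$ be the mesh-$0$ kernel. For $\lambda\ge\delta$,
$$\|\nabla^\varepsilon_j\phi_\lambda-\nabla_j^0\rho^0_\lambda*\bar u\|_\lambda\lesssim\delta^a\lambda^{-|j|}. \tag{25}$$
To see this, note that the two kernels have equal spatial integrals, as do their derivatives. So we may subtract from $\bar u$ its value at the spatial point considered. After scaling, changing the kernel then costs $(\varepsilon/\lambda)\lambda^a\le\varepsilon^a$. Replacing the lattice sum by an integral costs $O(\varepsilon^a)$.

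Since $\delta^a\le\delta^\theta\lambda^b$, (25) gives
$$\|\phi_\lambda-\phi'_\lambda\|_\lambda\lesssim E,\qquad\|\nabla^\varepsilon_j\phi_\lambda-\nabla_j^{\varepsilon'}\phi'_\lambda\|_\lambda\lesssim E\lambda^{-\theta}\lambda^{a-1}\quad(j\ge1).$$
So for $\lambda\ge\delta$, each of $\Xi_\lambda$, $\Gamma_\lambda$ and $\Upsilon[\phi_\lambda]$ differs from its primed version by at most $CE\lambda^{-\theta}$ times its own bound. Telescoping shows that the bounds (23) hold for the corresponding differences, with this extra factor.

Let $e(\lambda,t)=|R_\lambda-R'_\lambda|_{\lambda,t}$ for $\lambda>\delta$. Summation by parts gives $|S-S'|_{\lambda,0}\lesssim\lambda^{-2}(E+\delta/\lambda)$, so $e\lesssim E\lambda^{-3}$.

Subtract the two copies of (21) and integrate from $\delta$ to $\lambda$. Use (24) for $R_\delta$ and $R'_\delta$, and for the terms in which the difference does not fall on $R$. With $L=L_0+L_1+2$ and $t\ge2L\lambda^2$, we get
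$$e(\lambda,t)\lesssim\delta^\sigma+E\lambda^{\sigma-\theta}+\lambda^{a-\kappa}\sup_{\delta<\mu\le\lambda}e(\mu,t-L\lambda^2).$$
Here $\delta^\sigma\le E\lambda^{\sigma-\theta}$. After decreasing $\lambda_0$ and $T_0$, Lemma 9 gives $e\lesssim E\lambda^{\sigma-\theta}$ away from the initial layer. Hence, for some $L_2$,
$$|\Gamma_\lambda*S-\Gamma'_\lambda*S'|\lesssim E\lambda^{a_1-\theta}\qquad(\lambda>\delta,\ L_2\lambda^2\le t\le T).$$

By (25) and the $C^a_T$ bounds,
$$v-\rho^0_\lambda*v=(\phi_\delta-\phi_\lambda)-(\phi'_\delta-\phi'_\lambda)+O(\delta^a).$$
Therefore, for $\lambda>\delta$ and $L_2\lambda^2\le t\le T$,
$$|v-\rho_\lambda^0*v|\lesssim\big(\delta^\theta+ET^{(a_1-a)/2}\big)\lambda^b.$$
For $\lambda\le\delta$ the same holds, because the left side is $O(\lambda^a)$. Lemma 8 now gives
$$E\lesssim\delta^\theta+\|v(0)\|_{C^b}+ET^{(a_1-a)/2}.$$
For $T_0$ small, the last term can be absorbed. ∎

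**Corollary 11.** Given $K$ and $T$, there are $\delta_0,C>0$ with the following property. Take two data with meshes at most $\delta\le\delta_0$, and suppose that
$$\|\Xi\|,\quad\|\Xi'\|,\quad d_\delta(\Xi,\Xi'),\quad\|\bar u(0)\|_{C^a},\quad\|\bar u'\|_{C^a_T},\quad\delta^{-\theta}\|\bar u(0)-\bar u'(0)\|_{C^b}$$
are all at most $K$. Then $\|\bar u\|_{C^a_T}\le C$ and $\|\bar u-\bar u'\|_{C^b_T}\le C\delta^\theta$.

*Proof.* Divide $[0,T]$ into equal steps no longer than the time $T_0$ associated with $K+1$. Apply Proposition 10 successively. After each step, the difference is $O(\delta^\theta)$ in $C^b$ and bounded in $C^{a_1}$. By interpolation it is at most $1$ in $C^a$ for small $\delta$, so the next step can start. ∎

## 6. Proofs of the theorems

### Theorem 1(a)

Take $\theta<a$ in the small regime. Let $\Xi^{(\delta)}$ be built from $\varrho_\delta*\xi$. For $\delta'\le\delta$, two applications of Lemma 6 show that $\varrho_\delta*\xi$ and $\varrho_{\delta'}*\xi$ are $\delta$-coupled. So (13) shows that the limits $y^*_{\tau,k}$ exist.

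Apply Proposition 7 with $\kappa/2$. Use the individual bounds for $\lambda<\delta$ and the difference bound for $\lambda\ge\delta$. This gives
$$\big\|\,\|\Xi^{(\delta)}-\Xi^{(\delta')}\|\,\big\|_{L^p}\lesssim\delta^{\min(\theta,\kappa/2)}.$$
Hence $\Xi^{(\delta)}$ converges to a limit $\Xi^*$ in $L^p$, and almost surely along $\delta=2^{-l}$. Moreover, $d_\delta(\Xi^{(\delta)},\Xi^*)$ is bounded in $L^p$.

Write $u_l=u^{(2^{-l})}$ and define
$$T^*=\sup\{T:\ \liminf_l\|u_l\|_{C^a_T}<\infty\}.$$
This is positive by Proposition 10(a). For each fixed $\delta$, the kernels of $u_l$ and $u_{l'}$ satisfy $d_\delta\le1$ once $l,l'$ are large. So for $T<T^*$, Corollary 11 shows that $(u_l)$ is eventually bounded in $C^a_T$ and is Cauchy in $C^b_T$. Call its limit $u$.

For $0<t<T^*$, the $C^{a_1}$ bound gives $u_l(t)\to u(t)$ in $C^a$. Suppose $T^*<\infty$ and $\|u(t)\|_{C^a}$ stays bounded along a sequence $t\uparrow T^*$. Then Proposition 10(a) bounds the $u_l$ beyond $T^*$, a contradiction.

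Comparing an arbitrary datum with $u_l$ and letting $l\to\infty$ gives the following statement.

**(★)** Almost surely, for all $T<T^*$ and all $K$, there are $\delta_0,C>0$ with this property. Let a datum have mesh at most $\delta\le\delta_0$ and solution $u'$, and suppose
$$\|\Xi'\|,\quad d_\delta(\Xi',\Xi^*),\quad\|\bar u'(0)\|_{C^a},\quad\delta^{-\theta}\|\bar u'(0)-u_0\|_{C^b}\ \le\ K.$$
Then $\|\bar u'-u\|_{C^b_T}\le C\delta^\theta$.

Statement (★) holds for every $\theta\in(0,a)$, since it uses only Corollary 11 and $\|\Xi^{(2^{-l})}-\Xi^*\|\to0$. Together with the moment bounds, it proves (a). ∎

### Theorem 1(b)

Fix $\delta$. Let $\Xi^\varepsilon$ and $\Xi^{\varepsilon,\delta}$ be built from $\xi^\varepsilon$ and $\mathcal Q_{\varepsilon,\delta}\xi^\varepsilon$, with minimal constants. By Lemma 6 and Proposition 7, $\|\Xi^\varepsilon\|$ and $d_\delta(\Xi^\varepsilon,\Xi^{\varepsilon,\delta})$ are bounded in $L^p$, uniformly in $\varepsilon\le\delta$.

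We claim that $d_\delta(\Xi^{\varepsilon,\delta},\Xi^{(\delta)})\to0$ in probability as $\varepsilon\to0$.

The fields $B_\varepsilon*\varrho_\delta*\xi^\varepsilon$ converge pointwise in probability to $\varrho_\delta*\xi$. By (4), all their derivatives have bounded moments. So they converge locally uniformly, in every $L^p$.

By (8) and its difference version, the kernels in (R) converge weakly as measures, with bounded total variation. The convergence is uniform over $\lambda\in[\delta,1]$ and over bounded sets of Lipschitz test functions.

Induction on $n$ in (R) now shows that the minimal constants converge. A second use of (R) shows that $\Xi_\lambda^\tau(\psi)$ converges, uniformly over atoms of scales $\lambda\ge\delta$. This proves the claim.

By the triangle inequality,
$$\limsup_{\varepsilon\to0}\mathbb P\big(\|\Xi^\varepsilon\|+d_\delta(\Xi^\varepsilon,\Xi^*)>K\big)\lesssim K^{-1},$$
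uniformly in $\delta$. Also $\bar u^\varepsilon(0)\to u_0$ in $C^b$, by interpolation. Apply (★), and let first $\varepsilon\to0$, then $\delta\to0$, then $K\to\infty$. ∎

### Theorem 2

Choose $\theta_1>\theta$ in the large regime. By Lemma 6, $\xi^\varepsilon$ and $\varrho_{\delta'}*\xi$ are $\varepsilon$-coupled for $\delta'\le\varepsilon$. Give the first noise the corrected constants and the second the minimal ones.

For $\delta'$ small, hypotheses 1–3 of Proposition 7 hold with exponent $\theta_1$. Let $\delta'\to0$. Then
$$X_\varepsilon=\|\Xi^\varepsilon\|+d_\varepsilon(\Xi^\varepsilon,\Xi^*),$$
computed with exponents $(\kappa/2,\theta_1)$, is bounded in $L^p$. By Borel–Cantelli, almost surely $X_\varepsilon\le\varepsilon^{-2/p}$ for all small $\varepsilon$.

Choose $p$ with $4/p\le\min(\kappa/2,\theta_1-\theta)$. For $\lambda\le\sqrt\varepsilon$, the loss $\varepsilon^{-2/p}$ is at most $\lambda^{-\kappa/2}$. For $\lambda\ge\sqrt\varepsilon$ it is at most $(\lambda/\varepsilon)^{\theta_1-\theta}$, and there we bound $\Xi^\varepsilon$ by $\Xi^*$ plus the difference.

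So with exponents $(\kappa,\theta)$, both $\|\Xi^\varepsilon\|$ and $d_\varepsilon(\Xi^\varepsilon,\Xi^*)$ are almost surely bounded in $\varepsilon$. Also $\|\bar u^\varepsilon(0)-u_0\|_{C^{a-\theta}}\lesssim\varepsilon^\theta$. Now (★) with $\delta=\varepsilon$ gives (6). Countably many values of $\theta$ suffice, by interpolation. ∎

### Theorem 3

Let $f,f'$ be bounded by the normalised indicators of two boxes, with time radii $h,h'$ and space radii $\ell,\ell'$. The assumption on $Q$ gives
$$|\mathbb E\,\xi(f)\xi(f')|\lesssim(h+h'+|t-t'|)^{-1}(\ell+\ell'+|x-x'|)^{2\alpha-2}. \tag{26}$$
This implies (4) for any $\gamma_0<1/2$ and $\gamma_1<1-\alpha$. So $\theta_*$ can be taken arbitrarily close to $\alpha$. Once it is close enough, the corrected constants no longer depend on it.

Let $\xi^{\varepsilon,\eta}$ be the cell average of $\xi$, mollified in time at a scale $\eta\le\varepsilon^2$. For a bump $\psi$ we have $\xi^{\varepsilon,\eta}(\psi)=\xi(f)$, where $f$ is bounded by a multiple of the normalised indicator of a larger concentric box. If $\lambda\ge\varepsilon$, then $f-\psi$ gains a factor $\varepsilon/\lambda$. The cell covariances are $O(\varepsilon^{2\alpha-2})$, which gives (5). Thus $\xi^{\varepsilon,\eta}$ and $\xi$ are $\varepsilon$-coupled, uniformly in $\eta$.

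By (13), the corrected constants lie in a compact set $\mathcal K_\varepsilon$ that does not depend on $\eta$.

We use the Wong–Zakai theorem [IW, Ch. VI, §7] in the following form. For a finite-dimensional equation with smooth compactly supported coefficients, the solutions driven by mollified Brownian motion converge in probability to the Stratonovich solution. The convergence is uniform on bounded time intervals and over compact sets of starting points.

Regard the constants $c$ as extra coordinates, and truncate the coefficients. We can then choose $\eta(\varepsilon)$ so that the following holds for each $c\in\mathcal K_\varepsilon$, with probability at least $1-\varepsilon^2$. The two lattice solutions differ by at most $\varepsilon^2$ in parabolic $C^{a}$ norm, until time $1/\varepsilon$ or until the mollified one exceeds $1/\varepsilon$. Here uniform convergence upgrades to the time exponent $a/2<1/2$ by interpolation, since the mollified solutions have bounded Hölder moments at fixed $\varepsilon$.

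Use the corrected constants of $\xi^{\varepsilon,\eta(\varepsilon)}$. Theorem 2 and Borel–Cantelli finish the proof. ∎

**Remark.** The Gaussian noises of [CF] are white in time, with spatial covariance $(1-\Delta)^{1-d/2-\alpha}$. For $d\ge2$, or for $d=1$ and $\alpha\ge1/2$, they fall under Theorem 3.

For $d=1$ and $1/4<\alpha<1/2$, this operator maps a normalised smooth bump of radius $\ell$ at the origin to a function that is $O((\ell+|x|)^{2\alpha-2})$. So (26) still holds for bumps. Theorems 1 and 2 then apply with $\theta_*$ arbitrarily close to $2\alpha-1/2$.

## 7. Proof of Proposition 4

Condition (5) is immediate for $\alpha\le2-\beta$. Write $\ell=\bar\lambda$ for the space radius of a box. We show that, for every $\kappa>0$, bumps $\psi_l$ satisfy
$$|\operatorname{cum}(\xi^\varepsilon(\psi_1),\dots,\xi^\varepsilon(\psi_p))|\lesssim\prod_l\ell_l^{-\kappa}\sum_{\text{cyclic orders}}\prod_l(\ell_l+\ell_{l+1}+|z_l-z_{l+1}|)^{-\beta}. \tag{27}$$

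This suffices. Take $\gamma<\beta$ close to $\beta$, with $\gamma_0=\gamma/D$ and $\gamma_1=\gamma d/D$. Then
$$(\ell\ell')^{\beta/2}(\ell+\ell'+|z-z'|)^{-\beta}\lesssim(s_\lambda s_{\lambda'})^{-\gamma_0}w(q,q').$$
So (27) gives (4) with $\alpha=2-\beta-\kappa$. Since $\beta<2$, we have $0<\theta_*\le\alpha$ for small $\kappa$.

The kernel $(|z-z'|\vee\varepsilon)^{-\beta}$ varies by a bounded factor on boxes of scale $\varepsilon$. When averaging it, we may therefore replace $\lambda$ by $\ell$.

The average of one cycle in (2) is the trace of a product of $p$ operators with this kernel. They act between the $L^2$ spaces of the boxes, with normalised measures. If $\beta<D/2$, or if the two boxes are well separated, the Hilbert–Schmidt norm of such an operator is $\lesssim(\ell+\ell'+|z-z'|)^{-\beta}$. This proves (27) for $\beta<D/2$.

It remains to treat $\beta=D/2$ and pairs of boxes with $\ell'\le\ell$ at distance $O(\ell)$.

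**The case $p\ge3$.** Split the kernel dyadically according to the distance $h\ge\varepsilon$. Each piece has Hilbert–Schmidt norm $O(\ell^{-\beta})$. For $h\le\ell'$, Schur's test bounds its operator norm by $C\ell^{-\beta}(h/\ell')^{D/2}$. Interpolating and summing bounds the Schatten $3$-norm by $C\ell^{-\beta}\log(2/\ell')$. Hölder's inequality for traces gives (27).

**The case $p=2$.** The variables $\xi_i^\varepsilon(\vartheta)$ are tight, and their fourth cumulants are bounded by the previous case. By the Paley–Zygmund inequality, their variances are bounded.

If $\ell=\varepsilon$, (27) follows directly from (2). Otherwise write the covariance as $\int_{Z_\varepsilon}C^\varepsilon\Psi$, where $C^\varepsilon$ is the covariance function and $\Psi$ is the correlation of the two bumps. Let $\Psi_*$ be the correlation of $\vartheta$ with itself, and put
$$\tilde\Psi=\Psi-\Psi(0)\Psi_*/\Psi_*(0).$$
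The subtracted term contributes $O(\ell^{-D})$, by the variance bound. The function $\tilde\Psi$ has bounded support and satisfies $|\tilde\Psi(z)|\lesssim\ell^{-D}(1\wedge|z|/\ell)$. By (2), it contributes $O(\ell^{-D}\log(2/\ell))$. This proves (27). ∎
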